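\documentclass{amsart}
\usepackage{amsmath,amssymb,enumitem}

\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{question}[thm]{Question}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\M}{\operatorname{Mod}}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\Fix}{\operatorname{Fix}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\F}{\mathcal{F}}

\begin{document}

\title[Lifts, defects, and flat connections]
{Lifts, defects, and flat connections \\ of surface bundles over surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that, for each $g\geq2$, every genus--$g$ surface bundle over a closed surface of sufficiently large genus admits a smooth flat connection. This answers a question of Bestvina, Church, and Souto for all but finitely many base genera in each fiber genus. The proof lifts a monodromy factorization to the diffeomorphism group, controls the product of the lifts by a lamination, and cancels it along a curve with pseudo-Anosov monodromy. We also show that adding three trivial handles to the base makes any such bundle flat, and that the Atiyah--Kodaira bundles are flat.
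\end{abstract}

\maketitle
\setcounter{secnumdepth}{2}
\tableofcontents

\section{Introduction}

It has long been unknown whether a surface bundle over a surface can fail to be flat. The problem grew out of the work of Kotschick and Morita \cite{KM}, was posed explicitly by Bestvina, Church, and Souto \cite{BCS}, and is discussed in the surveys \cite{MT,ST}. We prove that, once the fiber is fixed, no such failure occurs over a base of large genus.

\begin{thmx}\label{thm:a}
For each $g\geq2$ there is an integer $h(g)$ such that every $\Sigma_g$--bundle over a closed surface of genus at least $h(g)$ is flat.
\end{thmx}

A bundle $E\to B$ with fiber $\Sigma_g$ is \emph{flat} if $E$ has a smooth foliation complementary to the fibers. Since $\Diff_0(\Sigma_g)$ is contractible \cite{EE}, this is equivalent to lifting the monodromy $\pi_1(B)\to\M(\Sigma_g)$ to a homomorphism into $\Diff(\Sigma_g)$. Theorem~\ref{thm:a} places no condition on the monodromy and does not alter the base. Non-flat bundles do exist over bases of higher dimension \cite{Morita}, and the full mapping class group does not lift even to homeomorphisms \cite{Markovic}. Over surfaces, the known obstructions apply only to connections with a prescribed leaf or symmetry \cite{BCS,Baykur}.

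The closest earlier result is that of Kotschick and Morita \cite{KM}; see also \cite{Bowden}. They used the perfectness of $\Diff_0(\Sigma_g)$ to make any bundle flat by a fiber sum with a trivial bundle, whose base genus depends on the given bundle. Commutator length is unbounded on $\Diff_0(\Sigma_g)$ \cite{BHW}, so that argument does not give a uniform genus. Our second theorem does.

\begin{thmx}\label{thm:b}
For $g\geq2$, the fiber sum of any $\Sigma_g$--bundle over a closed surface with the trivial bundle $\Sigma_g\times\Sigma_3\to\Sigma_3$ is flat.
\end{thmx}

In small base genus we have a criterion in terms of a single curve. It covers the Atiyah--Kodaira bundles, which were natural candidates for non-flat examples: those of branching order at least three have no flat connection invariant under the deck group \cite{BCS}.

\begin{thmx}\label{thm:c}
Let $g\geq2$. A $\Sigma_g$--bundle over a closed surface of genus at least $3$ is flat if some nonseparating simple closed curve has pseudo-Anosov monodromy. In particular, every Atiyah--Kodaira bundle is flat.
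\end{thmx}

These theorems do not answer the question of \cite{BCS} in full. It remains open for base genus $2\leq h<h(g)$, apart from the cases covered by Theorems~\ref{thm:c} and~\ref{thm:three}.

Our method resembles the one used by Baykur and Hamada \cite{BH} for sections of Lefschetz fibrations. They lift a monodromy factorization through the Birman exact sequence and follow the product of the lifts, a point-pushing map, as the lifts are changed. In their main examples this product cannot be removed. In \cite[Appendix~B]{BH} it is canceled by corrections transported by the monodromy. We lift through the extension $\Diff(\Sigma_g)\to\M(\Sigma_g)$, where we call the product of the lifts the \emph{defect}. Section~\ref{sec:tools} gives two ways of changing it.

The main construction is in Section~\ref{sec:lifts}. Each generator occurs exactly twice in the surface relation, and any two laminations can be straightened at once by an argument of Casson and Bleiler \cite{CB}. So the lifts can be chosen to carry one lamination correctly through the entire relation. The error that remains runs along the leaves, and a pseudo-Anosov map contracts it. Two further handles of the base then turn this approximate lift into an exact one. In Section~\ref{sec:handles} we find the three handles that this requires, using the coloring of subsurfaces of Bestvina, Bromberg, and Fujiwara \cite{BBF}, and prove Theorems~\ref{thm:a} and~\ref{thm:b}.

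\smallskip
\noindent\textit{Conventions.}
Surfaces and bundles are oriented, and homeomorphisms preserve orientation. Diffeomorphisms are $C^\infty$. Products act from right to left, and $[x,y]=xyx^{-1}y^{-1}$. The pair $(\Sigma,P)$ is a closed, possibly disconnected surface with finitely many marked points, such that $\Sigma\setminus P$ is hyperbolic. Elements of $\M(\Sigma,P)$ may permute the components and the marked points. Convergence of maps is uniform. We use freely that a homeomorphism of $(\Sigma,P)$ is a limit of diffeomorphisms, which may be taken to be the identity on a disk where it already is \cite{Munkres}. For foliations and laminations we follow \cite{FLP,CB,PH}.

\section{Lifts, defects, and flat connections}\label{sec:tools}

We first fix the terminology for lifts. We then show how to redistribute a small defect, and how to remove a defect supported in a suitable disk.

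\subsection{Monodromy lifts}

Standard generators of the fundamental group of the base give a factorization
\begin{equation}\label{eq:fact}
[\alpha_1,\beta_1]\cdots[\alpha_h,\beta_h]=1
\end{equation}
in $\M(\Sigma,P)$. We call $(\alpha_i,\beta_i)$ its $i$th \emph{handle}. A \emph{lift} is a choice of diffeomorphisms $a_i,b_i$ in these classes. Writing $K_i=[a_i,b_i]$, its \emph{defect} is $K_1\cdots K_h$. A bundle is flat exactly when its factorization has a lift with trivial defect.

A diffeomorphism of the base that fixes a disk induces an automorphism of the free group on the generators that fixes the relator. Such a \emph{change of basis} takes lifts to lifts and does not change the defect. Examples are
\[
(\alpha,\beta)\mapsto(\alpha\beta^n,\beta),\qquad
(\alpha,\beta)\mapsto(\alpha,\beta\alpha^n),\qquad
(\alpha,\beta)\mapsto(\alpha\beta\alpha^{-1},\alpha^{-1}).
\]
We will also use that a nonseparating simple loop $c$, together with the simple loops crossing it once, generates the fundamental group. Indeed, if $(d,c)$ is a standard pair, then the band sum of $d$ with any other standard generator crosses $c$ once.

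\begin{lem}\label{lem:cyclic}
If $\Sigma$ is connected, every virtually cyclic subgroup of $\M(\Sigma,P)$ lifts to a group of diffeomorphisms.
\end{lem}

\begin{proof}
The subgroup is finite, or is $A\rtimes\Z$, or is $A_1*_AA_2$, with $A,A_1,A_2$ finite. Finite subgroups lift \cite{Kerckhoff}. Two lifts of one finite subgroup are conjugate by a diffeomorphism isotopic to the identity, because its fixed set in Teichm\"uller space is connected. This provides the stable letter in the second case and matches the two lifts of $A$ in the third.
\end{proof}

\subsection{Moving a small defect}

\begin{lem}\label{lem:move}
Let $U_0,\dots,U_4$ be an open cover of $\Sigma$ such that $U_0,\dots,U_3$ miss $P$. There is $\eta>0$ with the following property. Let $x,y,\epsilon$ be diffeomorphisms of $(\Sigma,P)$, with $\epsilon$ within $\eta$ of the identity. Then there are diffeomorphisms $x',y'$ in the mapping classes of $x,y$ such that
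\[
\epsilon\,[x',y']=[x,y]\,\tau,
\]
where $\tau$ is supported in
\[
U_0\cup yU_1\cup yxU_2\cup yxy^{-1}U_3\cup[y,x]U_4 .
\]
If $x,y$ are the identity on a set disjoint from $U_0\cup\dots\cup U_3$, so are $x',y'$.
\end{lem}

\begin{proof}
A diffeomorphism close enough to the identity is a product of diffeomorphisms close to the identity, one supported in each member of a given finite open cover \cite[Proposition~A.1]{Militon}. So we can write $\epsilon=f_4f_1f_2f_3f_0$, with $f_i$ supported in $U_i$ and isotopic to the identity relative to $P$. Put
\[
x'=(f_1f_2f_3f_0)^{-1}\,x\,f_3f_0,\qquad
y'=f_0^{-1}\,y\,f_2f_3f_0 .
\]
Then
\[
\epsilon\,[x',y']=f_4\,x\,f_3\,y\,f_2\,x^{-1}f_1\,y^{-1}f_0 .
\]
Moving the $f_i$ to the right by conjugation gives the claim.
\end{proof}

\subsection{Absorbing a defect in a leaf}

We need the following theorem of Burago, Ivanov, and Polterovich \cite[Theorem~1.18]{BIP}: in an open disk or an open annulus, every element of the identity component of the compactly supported diffeomorphism group is a product of two commutators in that component. For the disk, the whole group is contractible \cite{Smale}.

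Let $f_1,\dots,f_4$ be diffeomorphisms of $(\Sigma,P)$. Regard them as labels on the petals of the standard rose in a surface $B_0$ of genus $2$ with one boundary component. Let $\Gamma$ be a finite connected graph immersed in the rose, and let $\widehat\Gamma$ be the surface obtained by thickening $\Gamma$ in $B_0$. A \emph{tube} over $\Gamma$ is a family of embeddings $\iota_v\colon D\to\Sigma\setminus P$ of a closed disk, one for each vertex, with disjoint images $D_v$, such that $f_j\iota_v=\iota_{v'}$ for each edge $v\to v'$ labeled $f_j$.

\begin{lem}\label{lem:absorb}
Suppose that there is a tube over $\Gamma$ and that $\widehat\Gamma$ has genus at least $2$. If $\phi$ is a diffeomorphism supported in the interior of some $D_{v_0}$, there are diffeomorphisms $f_j'$ in the mapping classes of the $f_j$ with
\[
[f_1',f_2'][f_3',f_4']=[f_1,f_2][f_3,f_4]\,\phi .
\]
Moreover, $f_j'(p)=f_j(p)$ whenever neither $p$ nor $f_j(p)$ lies in $\bigcup_vD_v$.
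\end{lem}

\begin{proof}
Form the flat $\Sigma$--bundle over $B_0$ with holonomy $f_1,\dots,f_4$. The tube is an embedded copy of $\widehat\Gamma\times D$ in the total space, on which the connection is the product connection. Extend $\widehat\Gamma$ by a thin band at $v_0$, so that it meets $\partial B_0$ in an arc $I$ next to the base point.

Since $\phi$ is a product of two commutators, there is a flat $D$--bundle over $\widehat\Gamma$ with holonomy supported in the interior of $D$ and with boundary holonomy $\phi$ concentrated on $I$. Contractibility of the structure group lets us realize it on $\widehat\Gamma\times D$, as a connection that is the product one near $\widehat\Gamma\times\partial D$ and near $(\partial\widehat\Gamma\setminus I)\times D$. Substitute it for the product connection. The bundle is unchanged, so the mapping classes are unchanged. The boundary holonomy is multiplied by $\phi$, and parallel transport along paths that miss the tube is not affected.
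\end{proof}

\section{Constructions of lifts}\label{sec:lifts}

Call a handle $(\alpha,\beta)$ \emph{full} if $\alpha,\beta$ preserve every component of $\Sigma$ and if, on each component, $\beta$ is pseudo-Anosov and $\langle\alpha,\beta\rangle$ is not virtually cyclic. The last condition says that $\alpha$ does not preserve the pair of invariant laminations of $\beta$. Our goal in this section is the following.

\begin{prop}\label{prop:main}
Consider a factorization \eqref{eq:fact} with $h\geq3$ whose first three handles preserve every component and every marked point. Assume that the third handle is full. Assume also that either the first handle is full, or $\Sigma$ is connected and $P=\emptyset$.

Then there are a union $N$ of disjoint closed disks, one around each point of $P$, and a lift whose defect is supported in the interior of $N$ and for which $a_1,b_1,a_2,b_2$ are the identity on $N$. In particular, the defect is trivial if $P=\emptyset$.
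\end{prop}

The conclusion is unaffected by simultaneous conjugation and by changes of basis within one handle. When $P=\emptyset$ it is unaffected by any change of basis. Put
\[
\delta=\alpha_3,\qquad\gamma=\beta_3^{-1},\qquad
W=[\alpha_4,\beta_4]\cdots[\alpha_h,\beta_h]\,[\alpha_1,\beta_1][\alpha_2,\beta_2].
\]
The relation reads
\begin{equation}\label{eq:W}
W=\gamma^{-1}\delta\gamma\delta^{-1}.
\end{equation}
Let $L$ be the pseudo-Anosov homeomorphism in the class $\gamma$. We call its unstable foliation $\F^u$ \emph{horizontal} and its stable foliation $\F^s$ \emph{vertical}. Thus $L$ stretches horizontal paths and shrinks vertical ones. Let $Z$ consist of the singular points and the marked points. In the universal cover of $\Sigma\setminus P$, the union of the prongs of a foliation at one point of $Z$ is a \emph{star}.

Fix a complete hyperbolic metric of finite area on $\Sigma\setminus P$. Let $\lambda^u$ be the geodesic lamination of $\F^u$, and let $\nu$ and $\nu'$ be the geodesic laminations in the classes $\delta\lambda^u$ and $\gamma^{-1}\delta\lambda^u$. By \eqref{eq:W}, the class $W$ takes $\nu$ to $\nu'$. Two pseudo-Anosov classes that share one invariant lamination share both, so fullness implies that $\nu$ is not an invariant lamination of $\gamma$. Hence $\nu\neq\nu'$ on each component.

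\subsection{The third handle}

\begin{lem}\label{lem:transverse}
After a change of basis in the third handle, a simultaneous conjugation, and an isotopy of the flat structure of $L$, the following hold.
\begin{enumerate}[label=(\roman*)]
\item There is a homeomorphism $\Delta$ in the class $\delta^{-1}$ such that $\mathcal G=\Delta^{-1}\F^u$ has the same singular points as $\F^s$ and is transverse to it.
\item The laminations $\nu,\nu'$, and their images under $C^1$--small diffeomorphisms, miss $Z$ and are transverse to $\F^s$.
\end{enumerate}
\end{lem}

\begin{proof}
Write $z(\cdot)$ for the number of unmarked zeros of a quadratic differential, or of the differential of a pseudo-Anosov class, summed over all components. Among the full bases of the third handle, choose one for which $z(\gamma)$ is maximal.

For large $k$ the class $\delta\gamma^k$ is pseudo-Anosov on every component, and its foliations converge projectively to $\delta\F^u$ and $\F^s$. It or its inverse is the second entry of a full basis, so $z(\delta\gamma^k)\leq z(\gamma)$. Let $Q$ be the quadratic differential with horizontal class $\delta\F^u$ and vertical class $\F^s$. A quadratic differential depends continuously on its two foliations \cite{GM}, and zeros can only split under perturbation. Therefore
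\[
z(Q)\leq z(\delta\gamma^k)\leq z(\gamma).
\]
On the other hand, collapsing the vertical saddle connections of $Q$ produces $\F^s$, and each collapse lowers the number of unmarked zeros by one. So $Q$ has no vertical saddle connections, and likewise no horizontal ones. Its foliations are then isotopic to $\F^s$ and to the image of $\F^u$ under $\delta$. This proves (i).

We next show that the geodesic laminations $\gamma^k\nu$ converge to $\lambda^u$ in the Hausdorff topology. A limit contains $\lambda^u$ and stays out of the cusps, so any other leaf of it is a diagonal of a complementary region of $\lambda^u$. Work in the universal cover. The ends of the vertical star belonging to this region alternate with the ideal vertices of the region. Thus a diagonal has at least two of these ends on each side, and so does every nearby geodesic. But a dense set of leaves of $\gamma^k\nu$ have the endpoints of nonsingular leaves of $L^k\mathcal G$. Such a leaf is transverse to $\F^s$, so it meets the star at most once and separates at most one end from the others. Hence no diagonal occurs.

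Finally, slit the flat surface of $L$ along initial segments of the horizontal prongs. This gives a train track neighborhood whose ties are vertical segments. Isotope it onto a neighborhood of $\lambda^u$ with smooth ties transverse to $\lambda^u$; see \cite{PH}. Filling each slit with a foliated disk containing one point of $Z$ recovers $\F^s$ up to isotopy. Every lamination that is $C^1$--close to $\lambda^u$ is now transverse to $\F^s$ and misses $Z$. Conjugating the factorization by a high power of $\gamma$ replaces $\nu,\nu'$ by $\gamma^k\nu,\gamma^k\nu'$. This gives (ii) and preserves (i).
\end{proof}

\subsection{The other handles}

Spell out $W=s_m\cdots s_1$ as a word of length $m=4(h-1)$ in the generators and their inverses, and let $\nu_i$ be the class $s_i\cdots s_1\nu$. On each component, $\nu_i$ is a minimal filling lamination. We have $\nu_0=\nu$ and $\nu_m=\nu'$, and the first handle runs through $\nu_4,\dots,\nu_8$. Choose $N$ small enough to miss all compact geodesic laminations and all unmarked points of $Z$.

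\begin{lem}\label{lem:chain}
After a change of basis that leaves the third handle and $W$ unchanged, the $\nu_i$ can be realized outside $N$, and the other handles can be lifted to homeomorphisms, so that:
\begin{enumerate}[label=(\roman*)]
\item the lift of $s_i$ carries $\nu_{i-1}$ onto $\nu_i$;
\item $\nu_4\cap\dots\cap\nu_8=\emptyset$;
\item $\nu_0$ and $\nu_m$ miss $Z$ and are transverse to $\F^s$;
\item the lifts of the first two handles are the identity on $N$.
\end{enumerate}
\end{lem}

\begin{proof}
We first arrange that $\nu_4,\dots,\nu_8$ include three distinct classes on each component. Write $(\alpha,\beta)$ for the first handle.

If this handle is full, replace $\alpha$ by $\alpha\beta^n$ with $n$ large. Then
\[
\nu_5=\beta^{-1}\nu_4,\qquad
\nu_6=\beta^{-n}\alpha^{-1}\nu_5,\qquad
\nu_7=\beta\nu_6 .
\]
On a component where $\beta$ fixes $\nu_4$, it does not fix $\alpha^{-1}\nu_4$, so $\nu_4,\nu_6,\nu_7$ are distinct. On any other component, $\nu_4,\nu_5,\nu_6$ are distinct for large $n$.

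Now let $\Sigma$ be connected and $P=\emptyset$. Since $\nu\neq\nu'$, some commutator in $W$ moves the lamination to which it is applied. A handle whose commutator does not can be exchanged with a neighbor, at the cost of conjugating it by that neighbor's commutator, and it keeps this property. So we may assume that $\nu_8\neq\nu_4$. If $\nu_5,\nu_6,\nu_7$ all lay in $\{\nu_4,\nu_8\}$, then the partial actions of $\alpha$ and $\beta$ on this two-element set would extend to permutations of it. These commute, which would force $\nu_8=\nu_4$.

Realize all the classes geodesically. On each component choose three distinct laminations $\mu,\mu',\mu''$ among $\nu_4,\dots,\nu_8$. By \cite{BS}, a transversal meets a geodesic lamination in a set of box dimension zero. So $\mu'\cap\mu''$ has dimension $0$ and $\mu$ has dimension $1$. Take a finite-dimensional family of diffeomorphisms, supported outside $N$, that moves each point of $\mu$ in every direction. The parameters for which the image of $\mu$ meets $\mu'\cap\mu''$ have codimension at least one. Hence we can move $\mu$ off $\mu'\cap\mu''$ by a $C^1$--small diffeomorphism. Use this new position for every occurrence of the class $\mu$. This gives (ii), and (iii) follows from Lemma~\ref{lem:transverse}.

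Each generator occurs exactly twice in $W$, as some $s_i$ and as the inverse of some $s_j$. So (i) asks only that its lift carry the pair $(\nu_{i-1},\nu_j)$ onto the pair $(\nu_i,\nu_{j-1})$. On each component, the two laminations of a pair are either equal or taut in the sense of Appendix~\ref{app:pairs}. Lemma~\ref{lem:pairs} provides the lift, and also gives (iv).
\end{proof}

From now on $\nu,\nu'$ denote these realizations of $\nu_0,\nu_m$, and $w$ is the product of the lifts of $s_m,\dots,s_1$. Thus $w(\nu)=\nu'$.

\subsection{An approximate lift}

\begin{lem}\label{lem:approx}
There are diffeomorphisms $A_n,\theta_n$ in the classes $\delta\gamma^n,\gamma$, and a homeomorphism $\theta$, with the following properties.
\begin{enumerate}[label=(\alph*)]
\item $\theta_n\to\theta$ and $A_n\theta_nA_n^{-1}\to\theta w$. In particular, $[A_n,\theta_n^{-1}]\to w^{-1}$.
\item If $T\subset\Sigma\setminus\nu$ is compact and $V$ is a neighborhood of $Z$, then $A_n^{-1}(T)\subset V$ for all large $n$.
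\item If $p\in\Sigma$ and $\xi\in\nu$ lie in the same component, there are $p_n\to p$ with $A_n(p_n)\to\xi$.
\end{enumerate}
\end{lem}

\begin{proof}
We work on one component, with the flat metric of $L$ and its stretch factor $\Lambda>1$. It suffices to construct homeomorphisms, since the three properties survive a close enough smoothing for each $n$.

\smallskip
\noindent\emph{Two vertical maps.}
The laminations $\nu$ and $L\nu'$ and the foliation $\mathcal G$ are transverse to $\F^s$ and represent the same class. In the universal cover, each of their leaves meets a vertical leaf or star at most once. So the leaves that cross a given vertical leaf, and their order along it, are determined by endpoints at infinity. The nonsingular leaves of $\mathcal G$ correspond to the non-boundary leaves of $\nu$, and the stars of $\mathcal G$ correspond to the complementary regions of $\nu$ \cite{Levitt}. Each region contains the center of its star, because each of its sides is crossed by one vertical prong at that center. The same is true for $L\nu'$.

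Slide each point of $\nu$ along its vertical leaf to the corresponding leaf of $L\nu'$. Extend this over each complementary region by a homeomorphism that preserves vertical leaves and is the identity near the center. The vertical arcs far out in the spikes of a region are short, so the extension is continuous. We obtain a homeomorphism $\sigma$, with $\sigma(\nu)=L\nu'$, which moves points along vertical paths of bounded length and is the identity on an open neighborhood $V_0$ of $Z$. The path from a point outside $V_0$ to its image stays outside $V_0$.

In the same way, slide each point of $\Sigma$ vertically to the corresponding leaf or star of $\mathcal G$. This is a continuous map $\pi_0$, monotone on each vertical leaf, which collapses the vertical gaps of $\nu$. Stopping each point a fixed fraction of the way gives homeomorphisms that are isotopic to the identity and converge to $\pi_0$. Put $\pi=\Delta\pi_0$. Then $\pi$ sends leaves of $\nu$ into horizontal leaves and complementary regions onto horizontal stars. Each fiber of $\pi$ meets $\nu$ in a finite set, and a fiber through a non-boundary leaf is a single point.

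Choose homeomorphisms $\pi_n\to\pi$ in the class $\delta^{-1}$, so close to $\pi$ that $L^{-n}\pi_n$ is within $1/n$ of $L^{-n}\pi$. Define
\[
A_n=\pi_n^{-1}L^n,\qquad\theta=\sigma^{-1}L,\qquad\psi=\theta w .
\]

\smallskip
\noindent\emph{Properties {\rm(b)} and {\rm(c)}.}
The set $\pi(T)$ lies in a union of compact initial segments of horizontal prongs, and $L^{-n}$ shrinks these segments to $Z$. This gives (b). A neighborhood $O$ of $\xi$ contains a one-point fiber of $\pi$. So there is a ball $O'$ with $\pi_n^{-1}(O')\subset O$ for all large $n$. Since $L$ is topologically mixing, the image under $L^n$ of any neighborhood of $p$ meets $O'$ for all large $n$. This gives (c).

\smallskip
\noindent\emph{Property {\rm(a)}.}
The map $\psi$ preserves $\nu$, and by \eqref{eq:W} its class is $\delta\gamma\delta^{-1}$. So $\pi\psi$ and $L\pi$ are homotopic, and suitable lifts of them send each leaf or region of $\nu$ into the same horizontal leaf or star. By compactness, $\pi\psi(p)$ and $L\pi(p)$ are joined by a horizontal path of length at most a constant $C$. Applying $L^{-n}$, we find
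\[
d\bigl(A_n^{-1}\psi(p),\,LA_n^{-1}(p)\bigr)\leq C\Lambda^{-n}+(1+\Lambda)/n
\]
for every $p$. Therefore
\begin{equation}\label{eq:first}
A_n^{-1}\psi A_n\longrightarrow L .
\end{equation}

We claim that also
\begin{equation}\label{eq:second}
\sigma_n:=A_n\sigma A_n^{-1}\longrightarrow\id .
\end{equation}
Take any points $p_n$ with $\sigma_n(p_n)\neq p_n$. Let $\ell_n$ be the image under $A_n$ of the v ertical path from $A_n^{-1}(p_n)$ to $\sigma A_n^{-1}(p_n)$, so that $\ell_n$ joins $p_n$ to $\sigma_n(p_n)$. The length of $\pi_n(\ell_n)$ is $O(\Lambda^{-n})$, so every Hausdorff limit of the $\ell_n$ lies in one fiber of $\pi$. Since $A_n^{-1}(\ell_n)$ misses $V_0$, property (b) shows that the limit also lies in $\nu$. It is therefore a connected finite set, that is, a point. This proves \eqref{eq:second}.

Now put $\theta_n=\sigma^{-1}A_n^{-1}\psi A_n$. By \eqref{eq:first}, $\theta_n\to\sigma^{-1}L=\theta$. By \eqref{eq:second},
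\[
A_n\theta_nA_n^{-1}=\sigma_n^{-1}\psi\longrightarrow\theta w .
\qedhere
\]
\end{proof}

\subsection{Proof of Proposition~\ref{prop:main}}

The first handle will move the small defect into the complement of $\nu$, the third will compress it near $Z$, and the second will help to absorb it.

\subsubsection*{Smoothing.}
By Lemma~\ref{lem:chain}(ii), there is an open cover $U_0,\dots,U_4$ with $\overline U_i\cap\nu_{4+i}=\emptyset$ for all $i$ and $\overline U_i\cap N=\emptyset$ for $i\leq3$. Let $\eta$ be as in Lemma~\ref{lem:move}, and put
\[
T=K_2^{-1}\bigl(\overline U_0\cup b_1\overline U_1\cup b_1a_1\overline U_2\cup b_1a_1b_1^{-1}\overline U_3\cup K_1^{-1}\overline U_4\bigr).
\]
By Lemma~\ref{lem:chain}(i), this compact set misses $\nu$. Write $R=K_4\cdots K_h$, so that $w=RK_1K_2$.

Keeping $w$ fixed, replace the lifts from Lemma~\ref{lem:chain} by nearby diffeomorphisms, and redefine $K_i$, $R$, and $T$ accordingly. We require that the first two handles remain the identity on $N$, that $T$ still miss $\nu$, and that
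\begin{equation}\label{eq:small}
K_1K_2\,w^{-1}R\ \text{ be within $\eta/2$ of the identity.}
\end{equation}
Write $x=a_2$ and $y=b_2$. After a further small perturbation, we may assume that $x(Z\setminus P)$ misses $Z\cup\nu$, and that no nontrivial reduced word of length at most two in $x,y$ is the identity on an open set disjoint from $N$.

\subsubsection*{Building tubes.}
Fix a finite connected cover $\Gamma_0$ of the rose with petals $x,y$, such that the corresponding cover of the one-holed torus has genus at least $2$. Form a graph $\Gamma$, labeled by $x,y$ and a letter $A$, as follows. Replace each edge $v\to v'$ of $\Gamma_0$, with label $s\in\{x,y\}$, by a path
\[
v\xrightarrow{\,s\,}\bullet\xrightarrow{\,A\,}\circ\xrightarrow{\,x\,}\circ\xleftarrow{\,A\,}\bullet\xrightarrow{\,s\,}v' .
\]
Then attach, at one vertex $v_1$ of $\Gamma_0$, a path
\[
v_0\xrightarrow{\,x\,}\bullet\xrightarrow{\,A\,}\circ\xrightarrow{\,x\,}\circ\xleftarrow{\,A\,}v_1 .
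\]
The cyclic orders at the vertices of $\Gamma_0$ are unchanged, so $\widehat\Gamma$ has genus at least $2$. The edges labeled $x$ or $y$ form a forest.

We place one copy of $\Gamma$ in $\Sigma$ for each $q\in Z\setminus P$, in the component of $q$. Put $v_0$ at $q$, and put the vertices of $\Gamma_0$ at generic points outside $N$. The $x$-- and $y$--edges then determine the positions of the vertices $\bullet$. Our assumptions on $x,y$ allow all these points, over all copies, to be distinct and to miss $\nu\cup N$, with only the points $v_0$ lying in $Z$.

The lamination $x(\nu)$ is filling, so it meets $\nu$ in each component. Choose there a point $\xi\in\nu$ with $x(\xi)\in\nu$. Given a large $n$, place each edge $\circ\to\circ$ at a pair of points $\zeta,x(\zeta)$, with $\zeta$ within $1/n$ of $\xi$, so that all vertices are distinct.

Each $A$--edge now runs from a fixed point outside $Z$ to a point near $\xi$ or $x(\xi)$. By Lemma~\ref{lem:approx}(c), there are diffeomorphisms $\kappa_n,\kappa_n'\to\id$ such that
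\[
A=\kappa_nA_n\kappa_n'
\]
sends the initial point of each $A$--edge to its terminal point. Here $\kappa_n'$ is supported in shrinking disks around the initial points, and $\kappa_n$ in shrinking disks around the points $\xi,x(\xi)$. By Lemma~\ref{lem:approx}(b), for large $n$ we have
\begin{equation}\label{eq:compress}
A^{-1}(T)=A_n^{-1}(T)\subset\bigcup_{q\in Z}\operatorname{int}D_q ,
\end{equation}
where $D_q$ is a disk around $q$ that shrinks to $q$ as $n\to\infty$.

Choose charts at the vertices that are compatible with the $x$-- and $y$--edges. Modifying $\kappa_n'$ near the initial points, we may prescribe the germs of $A$ there, so the charts become compatible with the $A$--edges too. A small enough disk then gives a tube over $\Gamma$. Modify $\kappa_n'$ once more near each $x(q)$, so that $A$ compresses $x(D_q)$ into the disk at the next vertex. The $A$--edge at $x(q)$ lies on no cycle, so $D_q$ can now be transported consistently over all of $\Gamma$. For large $n$ we obtain disjoint tubes outside $N$, one for each $q\in Z\setminus P$, with $D_{v_0}=D_q$.

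\subsubsection*{Canceling the defect.}
Put $\vartheta=\kappa_n'^{-1}\theta_n\kappa_n'$ and $K_3=[A,\vartheta^{-1}]$. By Lemma~\ref{lem:approx}(a), $K_3\to w^{-1}$. So by \eqref{eq:small}, the defect
\[
\epsilon=K_1K_2K_3R
\]
is within $\eta$ of the identity for large $n$. Fix such an $n$, large enough also that $D_q$ and $R^{-1}(D_q)$ lie in the interior of $N$ for all $q\in P$.

Apply Lemma~\ref{lem:move} to the first handle. Its commutator becomes $K_1'=\epsilon^{-1}K_1\tau$, and its lifts remain the identity on $N$. With $w'=RK_1'K_2$, we get
\[
K_3\,w'=K_2^{-1}\tau K_2=:\tau',
\]
which is supported in $T$.

Next let $\phi=A^{-1}\tau'A$. It is isotopic to the identity, as it is conjugate to a defect. Replace $\vartheta$ by $\vartheta\phi$. The third commutator becomes
\[
K_3'=[A,(\vartheta\phi)^{-1}]=\tau'^{-1}K_3\,\phi=w'^{-1}\phi ,
\]
so that
\[
R\,K_1'\,K_2K_3'=\phi .
\]
By \eqref{eq:compress}, $\phi$ is a product of diffeomorphisms $\phi_q$ supported in the disks $D_q$, for $q\in Z$.

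We have not changed $x$, $y$, or $A$, so the tubes are intact. For each $q\in Z\setminus P$, apply Lemma~\ref{lem:absorb} to the second and third handles, multiplying $K_2K_3'$ by $\phi_q^{-1}$. This disturbs neither the other tubes nor the values of $x,y$ on $N$. The remaining defect is
\[
R^{-1}\Bigl(\prod_{q\in P}\phi_q\Bigr)R ,
\]
which is supported in the interior of $N$. The third handle now represents $(\delta\gamma^n,\gamma^{-1})$, and a change of basis returns it to $(\delta,\gamma^{-1})$. \qed

\subsection{Proof of Theorem~\ref{thm:c}}

If the monodromy group is virtually cyclic, apply Lemma~\ref{lem:cyclic}. Otherwise, let $c$ be the given curve. The stabilizer of the pair of laminations of its monodromy is virtually cyclic. Since $c$ and the simple loops crossing it once generate $\pi_1(B)$, one of these loops has monodromy outside that stabilizer. Together with $c$ it forms a full handle, and Proposition~\ref{prop:main} applies with $P=\emptyset$.

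An Atiyah--Kodaira bundle is built from a regular cyclic cover $C\to C_0$ of degree at least $2$, where $C_0$ has genus at least $2$, and a finite cover $B\to C$. The total space is a cover of $B\times C$, ramified along the graph of $B\to C$ and its translates by the deck group. Let $r\colon B\to C_0$ be the composite. It has degree at least $2$, so $B$ has genus at least $3$. The monodromy along a loop $c$ is a lift to the fiber of the point-pushing map of $C_0$ along $r(c)$. If $r(c)$ fills $C_0$, this map is pseudo-Anosov \cite{Kra}. So is its lift to the closed fiber, because every preimage of the marked point is ramified.

It remains to find a nonseparating simple $c$ for which $r(c)$ fills. The measured laminations pulled back from $C_0$ form a closed subset of positive codimension in the space of measured laminations of $B$. Choose a uniquely ergodic filling lamination $\mu$ outside it, and nonseparating simple curves $c_k$ converging projectively to $\mu$. If no $r(c_k)$ filled, each $c_k$ would be disjoint from the preimage of a simple closed curve of $C_0$. In the limit, $\mu$ would have zero intersection with a pulled-back lamination, and so would be proportional to it. This contradiction completes the proof. \qed

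\section{Finding full handles}\label{sec:handles}

Let $G\subset\M(\Sigma_g)$ be a normal subgroup of finite index with the following two properties.
\begin{enumerate}[label=(G\arabic*)]
\item $G$ acts trivially on $H_1(\Sigma_g;\Z/3)$.
\item For $u\in G$ and a connected essential subsurface $Y$, possibly an annulus, either $uY=Y$ or the boundaries of $uY$ and $Y$ intersect essentially.
\end{enumerate}
The existence of a finite index subgroup satisfying (G2) is proved in \cite[Section~5]{BBF}. We will deduce Theorems~\ref{thm:a} and~\ref{thm:b} from the following statement.

\begin{thm}\label{thm:three}
Let $g\geq2$. A $\Sigma_g$--bundle over a closed surface $B$ is flat if its monodromy lies in $G$ over some subsurface of $B$ of genus $3$.
\end{thm}

We recall the consequences of (G1) from \cite{Ivanov}. An element of $G$ that preserves a multicurve fixes each of its curves and each complementary piece, and its restriction to a piece is trivial or has infinite order. Every element of $G$ is a product of pseudo-Anosov maps and powers of Dehn twists with disjoint supports, called its \emph{domains}. It fixes a curve exactly when that curve crosses no domain.

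Let $H$ be the monodromy group and put $H_0=H\cap G$. The canonical reduction system $\mathcal C$ of $H_0$ is invariant under $H$. On each piece of $\Sigma_g\setminus\mathcal C$, the group $H_0$ either acts through a trivial or infinite cyclic group, or contains two pseudo-Anosov classes with different laminations. We call the piece \emph{small} in the first case and \emph{large} in the second.

\subsection{Fixed curves}

For $U\subset H_0$, let $\Fix(U)$ be the set of essential nonperipheral curves in large pieces that are fixed by $U$. These are the curves that miss a certain subsurface, so chains of such sets have bounded length. An element $u$ with $\Fix(u)=\emptyset$ is pseudo-Anosov on every large piece.

\begin{lem}\label{lem:fix}
If $u,v\in H_0$, then $\Fix(uv^n)=\Fix(u)\cap\Fix(v)$ for all large $|n|$.
\end{lem}

\begin{proof}
Put $f=uv^n$. It suffices to show that, for each domain $Y$ of $v$, no curve $\ell$ crossing $Y$ is fixed by $f$. We use the subsurface distances $d_Y$ of \cite{MM}. The class $v$ acts loxodromically on the curve graph of $Y$.

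Suppose that $uY=Y$. Then $u$ does not interchange the two fixed points of $v$ at infinity. For an annulus this is because $u$ preserves orientation. Otherwise it is because $u$ would have nontrivial finite order on $Y$. So $f$ is loxodromic for large $|n|$, and it cannot fix the projection of $\ell$.

Suppose that $uY\neq Y$, and let $Y_i=f^iY$. By (G2), any two of these are equal or overlap. Since $Y_1=uY$ and $Y_{-1}=v^{-n}u^{-1}Y$, the distance $d_{Y_0}(Y_{-1},Y_1)$ tends to infinity with $|n|$. Behrstock's inequality \cite{Behrstock} says that for overlapping $Y',Y''$ and any $X$ crossing both, one of $d_{Y'}(X,Y'')$ and $d_{Y''}(X,Y')$ is at most a universal constant. By induction on $j-i$, it shows that for large $|n|$ the $Y_i$ are distinct and that $d_{Y_i}(Y_{i+1},Y_j)$ is at most this constant for $j>i$.

If $f$ fixes $\ell$, then one of $d_{Y_0}(\ell,Y_{\pm1})$ is large. Replacing $f$ by its inverse if necessary, assume it is $d_{Y_0}(\ell,Y_1)$. By invariance, $d_{Y_i}(\ell,Y_{i+1})$ is equally large for every $i$. Hence $d_{Y_i}(\ell,Y_0)$ is large for every $i<0$. But two multicurves have large distance in only finitely many subsurfaces \cite{MM}.
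\end{proof}

\subsection{Three full handles}

Call a basis \emph{admissible} if its first three handles have monodromy in $G$. For such a basis, let $B_3\subset B$ be the subsurface formed by these handles, and let $U$ be its monodromy group.

\begin{prop}\label{prop:full}
If there is an admissible basis, there is one whose first three handles are full on the union of the large pieces.
\end{prop}

\begin{proof}
We use the following \emph{slide}. Let $s$ be a standard generator of the complement of $B_3$, suitably oriented. Reroute the arc joining the third handle to the base point along $s$. This gives an admissible basis in which the third handle is conjugated by $s$ and the first two are unchanged. The group $H$ is generated by $U$ and the monodromies of these loops $s$.

\smallskip
\noindent\emph{Step 1: a change of basis in $B_3$ gives $\Fix(\beta_i)=\Fix(U)$ for $i=1,2,3$.}
Choose a nonseparating simple loop $c$ in $B_3$ with $\Fix(c)$ minimal. If a simple loop $d$ crosses $c$ once, then $dc^n$ is simple and nonseparating. By Lemma~\ref{lem:fix} and minimality, $\Fix(c)\subset\Fix(d)$. Since $c$ and these loops $d$ generate $\pi_1(B_3)$, we have $\Fix(c)=\Fix(U)$. Now take a basis of $B_3$ in which each $\beta_i$ crosses $c$ once, and apply a high power of the Dehn twist about $c$. Each $\beta_i$ becomes conjugate in $U$ to an element $uc^{\pm n}$ with $u\in U$, and Lemma~\ref{lem:fix} applies.

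\smallskip
\noindent\emph{Step 2: we can arrange that $\Fix(U)=\emptyset$.}
Choose an admissible basis with $\Fix(U)$ minimal, and apply Step~1. A slide along $s$ replaces $\Fix(U)$ by $\Fix(U)\cap s\Fix(U)$. By minimality and the bound on chains, $s\Fix(U)=\Fix(U)$. So $\Fix(U)$ is invariant under $H$.

Suppose that it contains a curve in a large piece $S$. The $H_0$--orbit of this curve fills $S$. Hence $U$ acts trivially on $S$, and on every piece in the $H$--orbit of $S$. So there is a loop $t$ in the complement of $B_3$ whose monodromy lies in $G$ and is pseudo-Anosov on $S$. Cut $B$ along $\beta_3$, and push one of the two boundary circles along $t$, avoiding the first two handles. Modulo the normal closure of $\beta_3$, this multiplies $\alpha_3$ by $t^{\pm1}$. The new basis is admissible, its first two handles are unchanged, and its third handle fixes no curve in $S$. This contradicts minimality.

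\smallskip
\noindent\emph{Step 3: fullness.}
Among admissible bases in which $\beta_1,\beta_2,\beta_3$ are pseudo-Anosov on every large piece, choose one that maximizes the number of large pieces on which $U$ is not cyclic. Let $J$ be the set of these pieces.

We first make all three handles full on the pieces in $J$. Write the product of their commutators as
\[
u_1v_1u_2v_2u_3v_3,\qquad u_i=\alpha_i\beta_i\alpha_i^{-1},\quad v_i=\beta_i^{-1}.
\]
The $i$th handle is full on $S$ exactly when $u_i$ and $v_i$ have different pairs of laminations there. Let $t$ be the product of a string of consecutive letters in this word. Conjugating each letter of the string by $t^n$ is a change of basis, given by a Dehn twist in $B_3$. For two such pairs $\Pi,\Pi'$, the equation $t^n\Pi=\Pi'$ either holds for at most one $n$, or $t$ preserves $\Pi$. So for large $n$ no full handle is spoiled on any piece.

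Suppose that the $i$th handle is not full on some $S\in J$, and let $\Pi$ be its pair of laminations. Consider the strings that begin with $v_i$ or end with $u_i$. If all their products preserved $\Pi$, then so would all six letters. Then every $\alpha_j$ would preserve $\Pi$ as well, and $U$ would be cyclic on $S$. So the product of one of these strings moves $\Pi$, and the corresponding twist makes the $i$th handle full on $S$. After finitely many steps all three handles are full on every piece in $J$.

After a slide along $s$, the new group $U$ is not cyclic on the pieces in $J\cup sJ$. By maximality, $sJ=J$. On a large piece $S\notin J$, the group $U$ preserves a pair of laminations $\Pi_S$, and it must remain cyclic there after the slide. So $s\Pi_S=\Pi_{sS}$. Thus $H_0$ preserves $\Pi_S$, which is impossible on a large piece. Therefore $J$ contains every large piece.
\end{proof}

\subsection{Proofs of Theorems~\ref{thm:a} and~\ref{thm:b}}

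\begin{proof}[Proof of Theorem~\ref{thm:three}]
Take the basis of Proposition~\ref{prop:full}. Cut $\Sigma_g$ along $\mathcal C$ and collapse each boundary circle to a marked point. The factorization descends to the resulting pair $(\Sigma,P)$, and its first three handles preserve every component and every marked point. On the union of the large components, take the lift given by Proposition~\ref{prop:main}.

The stabilizer in $\pi_1(B)$ of a small component acts on it through a virtually cyclic group, which lifts by Lemma~\ref{lem:cyclic}. Inducing this action to the orbit of the component, we obtain a lift with trivial defect on the union of the small components. On each of them the first two handles lie in a cyclic group. Replace their lifts by powers of one diffeomorphism that is the identity near the marked points. Their commutators remain trivial.

We now have a lift on all of $\Sigma$, and disks $N$ around $P$, such that the defect is supported in the interior of $N$ and $a_1,b_1,a_2,b_2$ are the identity on $N$. Remove much smaller disks around $P$ and glue in annuli to recover $\Sigma_g$. The disks of $N$ become a union $M$ of annular neighborhoods of the curves of $\mathcal C$. Modify each lift very near $P$ and extend it over the new annuli. By twisting in these annuli, we can make each extension represent the required class in $\M(\Sigma_g)$. If the modifications are made close enough to $P$, the defect
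\[
\phi=K_1K_2R,\qquad R=K_3\cdots K_h,
\]
is supported in the interior of $M$. Moreover $a_1,b_1,a_2,b_2$ preserve each annulus of $M$ and are the identity near its boundary.

It follows that $R$ also preserves each annulus and is the identity near $\partial M$. The defect is trivial in $\M(\Sigma_g)$, and the twists about $\mathcal C$ are independent. So $\phi$ has zero twisting in each annulus. The same is true of the commutators $K_1,K_2$, and hence of $R$. By \cite[Theorem~1.18]{BIP}, the restriction of $R^{-1}$ to $M$ is a product of two commutators of diffeomorphisms supported in slightly smaller annuli. Redefine $a_1,b_1,a_2,b_2$ on $M$ to be these four diffeomorphisms. Restore their mapping classes by powers of fixed twists in the unused collars of $M$, which does not affect their commutators. The defect is now trivial.
\end{proof}

Theorem~\ref{thm:b} follows at once, since the base of the fiber sum contains a subsurface of genus $3$ with trivial monodromy.

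For Theorem~\ref{thm:a}, let $k$ be the index of $G$ in $\M(\Sigma_g)$, and put
\[
h(g)=3k^2 .
\]
We use a pigeonhole argument in the manner of Dunfield and Thurston \cite{DT}. Given $k$ handles, two of the $k+1$ products $1,\alpha_1,\dots,\alpha_1\cdots\alpha_k$ agree modulo $G$. So some band sum $\alpha_{i+1}\cdots\alpha_j$ lies in $G$. It is a simple loop that crosses $\beta_j$ once.

A subsurface of genus $k^2$ therefore contains $k$ disjoint handles whose second entries lie in $G$. Applying the same argument to these gives a handle with both entries in $G$. A base of genus at least $3k^2$ contains three disjoint such handles, and Theorem~\ref{thm:three} applies. \qed

\subsection{Epilogue: bases of small genus}

We used the group $G$ to find simple closed curves with pseudo-Anosov monodromy on the large pieces. In small base genus such curves need not exist. For example, remove a tubular neighborhood of the diagonal from $\Sigma_h\times\Sigma_h$ and double the result along its boundary. This is a $\Sigma_{2h}$--bundle over $\Sigma_h$. Both halves of the fiber are large, but every simple closed curve in the base has a multitwist as its monodromy. Our method does not apply to it.

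\begin{question}
Is this bundle smoothly flat for every $h\geq2$?
\end{question}

Base genus two presents a separate difficulty. Lemma~\ref{lem:approx} still gives an approximate lift when one handle is full, but we needed two further handles to make the lift exact.

\begin{question}
Does the first assertion of Theorem~\ref{thm:c} hold over a surface of genus $2$?
\end{question}

\appendix
\section{A method for straightening two laminations}\label{app:pairs}

Let $\Sigma$ be connected. We consider images of minimal filling geodesic laminations of $\Sigma\setminus P$ under diffeomorphisms that are isotopic to the identity and supported outside $N$. Two of them form a \emph{taut pair} if they are transverse and no two of their leaves meet twice in the universal cover. Distinct minimal filling geodesic laminations cross at angles bounded away from zero. So they form a taut pair, and they continue to do so after a $C^1$--small perturbation.

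The following is the argument of \cite[Lemma~6.1]{CB}, in the form that we need. It applies equally to a mapping class between two different components.

\begin{lem}\label{lem:pairs}
Let $(\lambda,\mu)$ and $(\lambda',\mu')$ be taut pairs, or let $\lambda=\mu$ and $\lambda'=\mu'$. Suppose that a mapping class takes the isotopy classes of $\lambda,\mu$ to those of $\lambda',\mu'$. Then it is represented by a homeomorphism carrying $\lambda$ onto $\lambda'$ and $\mu$ onto $\mu'$. If the class fixes each marked point, the homeomorphism can be taken to be the identity on $N$.
\end{lem}

\begin{proof}
If $\lambda=\mu$, we may assume that $\lambda$ and $\lambda'$ are geodesic and add an auxiliary geodesic lamination. So it suffices to treat taut pairs.

In the universal cover, two leaves of a taut pair cross exactly when their endpoints are linked. The order of the crossings along a leaf is also determined by endpoints. The action of the mapping class on the circle at infinity therefore gives a homeomorphism $\lambda\cap\mu\to\lambda'\cap\mu'$ that preserves the order along every leaf.

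Cover $\lambda\cap\mu$ by finitely many disjoint rectangles, with sides in leaves, in each of which the two laminations form a product grid. The rest of $\lambda\cup\mu$ lies in finitely many bands of parallel arcs joining the sides of these rectangles. What remains of the surface is a finite union of disks, each containing at most one marked point. The corresponding leaves of $\lambda'$ and $\mu'$ give a decomposition of the same combinatorial type.

Extend the map over each rectangle as a product of two interval homeomorphisms. Extend it over each band, taking arcs to the corresponding arcs, and then over the disks. A component of $N$ lies in the disk containing its marked point in both decompositions, so the last extension can be the identity on $N$ when the marked points are fixed. The resulting homeomorphism has the prescribed action at infinity, and hence lies in the prescribed class.
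\end{proof}

\begin{thebibliography}{99}

\bibitem{Baykur} R.~\.{I}. Baykur, \emph{Flat bundles and commutator lengths}, Michigan Math. J. \textbf{63} (2014).

\bibitem{BH} R.~\.{I}. Baykur and N.~Hamada, \emph{Sections, pseudosections, and multisections of Lefschetz fibrations}, arXiv:2610.01776.

\bibitem{Behrstock} J.~Behrstock, \emph{Asymptotic geometry of the mapping class group and Teichm\"uller space}, Geom. Topol. \textbf{10} (2006).

\bibitem{BBF} M.~Bestvina, K.~Bromberg, and K.~Fujiwara, \emph{Constructing group actions on quasi-trees and applications to mapping class groups}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{122} (2015).

\bibitem{BCS} M.~Bestvina, T.~Church, and J.~Souto, \emph{Some groups of mapping classes not realized by diffeomorphisms}, Comment. Math. Helv. \textbf{88} (2013).

\bibitem{BS} J.~Birman and C.~Series, \emph{Geodesics with bounded intersection number on surfaces are sparsely distributed}, Topology \textbf{24} (1985).

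\bibitem{Bowden} J.~Bowden, \emph{Flat structures on surface bundles}, Algebr. Geom. Topol. \textbf{11} (2011).

\bibitem{BHW} J.~Bowden, S.~Hensel, and R.~Webb, \emph{Quasi-morphisms on surface diffeomorphism groups}, J. Amer. Math. Soc. \textbf{35} (2022).

\bibitem{BIP} D.~Burago, S.~Ivanov, and L.~Polterovich, \emph{Conjugation-invariant norms on groups of geometric origin}, Adv. Stud. Pure Math. \textbf{52} (2008).

\bibitem{CB} A.~Casson and S.~Bleiler, \emph{Automorphisms of surfaces after Nielsen and Thurston}, Cambridge University Press, 1988.

\bibitem{DT} N.~Dunfield and W.~Thurston, \emph{Finite covers of random $3$--manifolds}, Invent. Math. \textbf{166} (2006).

\bibitem{EE} C.~Earle and J.~Eells, \emph{A fibre bundle description of Teichm\"uller theory}, J. Differential Geom. \textbf{3} (1969).

\bibitem{FLP} A.~Fathi, F.~Laudenbach, and V.~Po\'enaru, \emph{Travaux de Thurston sur les surfaces}, Ast\'erisque \textbf{66--67} (1979).

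\bibitem{GM} F.~Gardiner and H.~Masur, \emph{Extremal length geometry of Teichm\"uller space}, Complex Variables Theory Appl. \textbf{16} (1991).

\bibitem{Ivanov} N.~Ivanov, \emph{Subgroups of Teichm\"uller modular groups}, Transl. Math. Monogr. \textbf{115}, Amer. Math. Soc., 1992.

\bibitem{Kerckhoff} S.~Kerckhoff, \emph{The Nielsen realization problem}, Ann. of Math. \textbf{117} (1983).

\bibitem{KM} D.~Kotschick and S.~Morita, \emph{Signatures of foliated surface bundles and the symplectomorphism groups of surfaces}, Topology \textbf{44} (2005).

\bibitem{Kra} I.~Kra, \emph{On the Nielsen--Thurston--Bers type of some self-maps of Riemann surfaces}, Acta Math. \textbf{146} (1981).

\bibitem{Levitt} G.~Levitt, \emph{Foliations and laminations on hyperbolic surfaces}, Topology \textbf{22} (1983).

\bibitem{MT} K.~Mann and B.~Tshishiku, \emph{Realization problems for diffeomorphism groups}, arXiv:1802.00490.

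\bibitem{Markovic} V.~Markovic, \emph{Realization of the mapping class group by homeomorphisms}, Invent. Math. \textbf{168} (2007).

\bibitem{MM} H.~Masur and Y.~Minsky, \emph{Geometry of the complex of curves I, II}, Invent. Math. \textbf{138} (1999), and Geom. Funct. Anal. \textbf{10} (2000).

\bibitem{Militon} E.~Militon, \emph{Commutator length of annulus diffeomorphisms}, arXiv:1105.4443.

\bibitem{Morita} S.~Morita, \emph{Characteristic classes of surface bundles}, Invent. Math. \textbf{90} (1987).

\bibitem{Munkres} J.~Munkres, \emph{Obstructions to the smoothing of piecewise-differentiable homeomorphisms}, Ann. of Math. \textbf{72} (1960).

\bibitem{PH} R.~Penner with J.~Harer, \emph{Combinatorics of train tracks}, Ann. of Math. Stud. \textbf{125}, Princeton University Press, 1992.

\bibitem{ST} N.~Salter and B.~Tshishiku, \emph{Surface bundles in topology, algebraic geometry, and group theory}, Notices Amer. Math. Soc. \textbf{67} (2020).

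\bibitem{Smale} S.~Smale, \emph{Diffeomorphisms of the $2$--sphere}, Proc. Amer. Math. Soc. \textbf{10} (1959).

\end{thebibliography}

\end{document}
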